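\documentclass{amsart}

\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\fu}{\mathfrak{u}}
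\newcommand{\fg}{\mathfrak{g}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\dt}{\mathrm{det}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{A Universality Theorem for Stable Sheaf Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper asks which representations occur in the cohomology of line bundles on flag varieties in characteristic $p$. We prove that every homogeneous strict polynomial functor over $\overline{\F}_p$ becomes a direct summand of the stable cohomology of a line bundle after a number of Frobenius twists that is logarithmic in its degree. In particular, every irreducible polynomial representation occurs up to twist, and every finite dimensional algebra is the endomorphism algebra of a summand. The result holds for all primes, and it is false without the twist.
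\end{abstract}

\maketitle

\section{Introduction}

Let $Fl_n$ be the variety of complete flags in $\kk^n$. Describing the cohomology of its line bundles $\cO(\lambda)$, $\lambda\in\Z^n$, as representations of $\GL_n$ is a long-standing problem in positive characteristic \cite{survey}, \cite[Problem 1.1]{GRV}. In characteristic zero every non-zero cohomology group is irreducible, and every irreducible representation occurs \cite{bott}. In characteristic $p$, the known structure theorems say that certain groups still resemble Weyl modules. Non-zero groups $H^0$ and $H^1$ have simple socle \cite{andersen}, and for large $p$ so does the cohomology of a generic weight \cite[Theorem 5.19]{survey}. The characters were found by Donkin for $n=3$ \cite{donkin}, and by Kyomuhangi, Marangone, Raicu and Reed for line bundles on the incidence correspondence \cite{KMRR}.

Our setting is the stabilization theorem of Raicu and VandeBogert \cite{RV}: for $\lambda\in\Z^r$ there are strict polynomial functors $\mathcal P^j_\lambda$ with
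\[H^j\big(Fl_N,\cO(\lambda_1,\dots,\lambda_r,0,\dots,0)\big)=\mathcal P^j_\lambda(\kk^N)\qquad\text{for }N\gg0.\]
Their calculations show that these groups can be large direct sums of trivial modules. It is natural to ask which other indecomposable summands are possible. Up to Frobenius twist, the answer is all of them. From now on $p$ is any prime and $\kk=\overline{\F}_p$.

\begin{theorem}\label{main}
Let $F$ be a homogeneous strict polynomial functor of degree $d\geq1$, and suppose that $p^{e-1}\geq 2d^2$. Then the Frobenius twist $F^{(e)}$ is a direct summand of $\mathcal P^j_\lambda$ for some $\lambda$ and $j$.
\end{theorem}

This is an instance of Murphy's law, in the spirit of \cite{vakil}. Its source is the family of \emph{arithmetic complexes} $C_\bullet(\underline w)$ of \cite{RV}, which compute the stable cohomology of ribbon Schur functors. Fiorindo, Reed, Roshan Zamir and Yu \cite{FRRY} found a uniform symmetry of these complexes for the weights $(x,1^d)$. We use weights with widely spaced $p$-adic digits instead, for which the complexes contain arbitrary simplicial complexes (Section \ref{arithmetic}). Ribbons do not correspond to line bundles, so Section \ref{admissible} first shows that summands of line bundle cohomology are closed, within the Steinberg block, under enough operations to produce them. Section \ref{results} uses simplicial complexes to encode linear equations over the group algebra of a symmetric group, and deduces Theorem \ref{main}. The following consequences and complement are proved in Section \ref{applications}.

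\begin{theorem}\label{second}
Say that a module \emph{occurs} if it is a direct summand of some group $H^j(Fl_N,\cO(\lambda))$.
\begin{enumerate}
\item[$i)$] If $\mu$ is a partition of $d\geq1$ and $p^{e-1}\geq2d^2$, then the simple $\GL_N$-module $L(p^e\mu)$ occurs for all $N\gg0$.
\item[$ii)$] Every finite dimensional $\kk$-algebra is the endomorphism algebra of a module that occurs.
\item[$iii)$] The $\GL_N$-module $\kk^N\otimes S^{p-1}\kk^N$ does not occur for any $N\geq 2$. Thus the twist cannot be omitted from Theorem \ref{main}.
\end{enumerate}
\end{theorem}

\section{Admissible Complexes}\label{admissible}

Our references for algebraic groups and polynomial functors are \cite{jantzen} and \cite{FS}. Let $\cD_n$ be the bounded derived category of finite dimensional rational $\GL_n$-modules. Its objects are always taken to be homogeneous for the center, so they have a degree. An object is \emph{polynomial} if its cohomology is. We write $C\mid D$ when $C$ is a direct summand of $D$, $\fib$ for the mapping cone shifted by $[-1]$, $R\Gamma(G,-)$ for rational cohomology, and $G_e$ for the $e$-th Frobenius kernel. The contravariant duality $\#$ exchanges the induced module $\nabla(\lambda)$ with the Weyl module $\Delta(\lambda)$, and the Schur functor $\bS_\lambda$ with the Weyl functor $\bW_\lambda$.

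For $C\in\cD_a$ and $D\in\cD_b$ put $C\circ D=R\Gamma(C(\cQ)\otimes D(\cR))\in\cD_{a+b}$, where $\cQ$ and $\cR$ are the tautological quotient and subbundle on the Grassmannian of rank $a$ quotients of $\kk^{a+b}$. This product is associative, and $H(\lambda):=R\Gamma(Fl_n,\cO(\lambda))$ satisfies $H(\lambda)\circ H(\mu)=H(\lambda,\mu)$.

Let $V=\kk^n$. On derived categories, evaluation of polynomial functors at $V$ has a right adjoint $\bP$, given in degree $d$ by
\[\bP(C)(E)=R\Gamma\big(\GL(V),\,C\otimes S^d(E\otimes V^*)\big).\]
For a module $M$, the functor $H^0\bP(M)$ depends only on the largest polynomial submodule of $M$, and that submodule is its value at $V$.

\begin{lemma}\label{P}
Let $C\in\cD_n$, and let $Y$ be a bounded complex of functors of degree $d$.
\begin{enumerate}
\item[$i)$] $\bP\nabla(\lambda)=\bS_\lambda$ if $\lambda_n\geq0$, and $\bP\nabla(\lambda)=0$ otherwise.
\item[$ii)$] $\bP(C)(V)=C$ if $C$ is polynomial. Also $\bP(Y(V))=Y$ if $n\geq d$, or if $Y$ is filtered by Schur functors with at most $n$ rows.
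\item[$iii)$] Restricting functions on $\Hom(\kk^N,V)$ to the open set of surjections gives an isomorphism $\bP(C)(\kk^N)\to C\circ\kk$ for $N\gg0$, and for all $N\geq n$ if $C$ is polynomial. In particular $\mathcal P^j_\lambda=H^j\bP H(\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part $i)$ follows from the Cauchy filtration and the orthogonality of Weyl and induced modules. The other parts may be checked on the generators $\nabla(\lambda)$ and $\bS_\lambda$, which gives $ii)$. If $\lambda_n\geq0$, the map in $iii)$ is an injective endomorphism of $\bS_\lambda\kk^N$ by Kempf vanishing. If $n-N\leq\lambda_n<0$ both sides vanish, since $\cO(\lambda_n)$ has no cohomology on $\mathbb P^{N-n}$.
\end{proof}

\begin{definition}
An object of $\cD_n$ is \emph{geometric} if it is a direct summand of a shift of some $H(\lambda)$. An object $C\in\cD_n$ is \emph{admissible} if for each $t\in\Z$ the object $\bP(C\otimes\dt^t)(\kk^N)$ is geometric for $N\gg0$.
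\end{definition}

Geometric objects are closed under $\circ$, under twists by $\dt$ and, by Serre duality, under $\#$. They include all $\nabla(\lambda)$ and $\Delta(\lambda)$, and they are admissible. By Lemma \ref{P},
\begin{equation}\label{goal}
\text{if $C$ is admissible, then }H^0\bP(C)\mid\mathcal P^j_\lambda\text{ for some $\lambda$ and $j$.}
\end{equation}

Next fix a decomposition $V=V_a\oplus V_b$ into the first $a$ and the last $b$ coordinates. Let $P=L\ltimes U$ be the stabilizer of $V_a$ in $G=\GL(V)$, so that $L=\GL_a\times\GL_b$ and $\fu=\Hom(V_b,V_a)$. For dominant $\mu\in\Z^b$ and $M\in\cD_{a+b}$ put
\[r_\mu M=\RHom_{\GL_b}\big(\Delta(\mu),R\Gamma(U,M)\big)\in\cD_a .\]
Here $\Delta(\mu)$ may be replaced by the character $\mu$ of the upper triangular Borel subgroup, so $r_\mu r_\kappa=r_{(\mu,\kappa)}$ whenever $(\mu,\kappa)$ is dominant.

We need two forms of Ringel duality, both found in \cite{touze}. For a partition $\nu$ of $m$ with conjugate $\nu'$, and a cosimplicial vector space $E^\bullet$ whose normalization is $E[-1]$,
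\begin{equation}\label{ringel}
\RHom\big(\Lambda^m(E^*\otimes-),\bS_\nu\big)=\bW_{\nu'}E,\qquad \bW_\nu(E^\bullet)\cong\bS_{\nu'}E\,[-m].
\end{equation}

\begin{lemma}\label{sea}
Suppose that $r_\mu M$ has degree $d\geq0$ and that $\mu_1\leq-d$. Put $\nu=(-\mu_b,\dots,-\mu_1)$. For $N\gg0$,
\[\bP(r_\mu M)(\kk^N)\cong M\circ\bW_{\nu'}(\kk^{N-a-b})\,[\,|\nu|\,].\]
\end{lemma}

\begin{proof}
Let $E=\kk^N$ and $W=\kk^b$. On $\Hom(E,V)\times\Hom(V,W)$ let $\mathcal K$ be the Koszul complex of the composite map $E\to W$, with terms $\Lambda^i(E\otimes W^*)\otimes\cO$. We compute $R\Gamma(\GL(V)\times\GL(W),M\otimes\bS_\nu W\otimes\mathcal K)$ in two ways. The centers force degree $d$ in $E$.

First, $\bS_\nu W\otimes\Lambda^i(E\otimes W^*)$ is polynomial in $W$ for $i\leq d$. By Lemma \ref{P} $iii)$ we may therefore restrict to surjections $V\to W$, that is, to the Grassmannian $G/P$. There the Koszul complex resolves $S^d(E\otimes\cR^*)$, and Frobenius reciprocity gives
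\[R\Gamma\big(P,M\otimes\bS_\nu(V/V_a)\otimes S^d(E\otimes V_a^*)\big)=\bP(r_\mu M)(E).\]

Second, for $N\gg0$ we may restrict to surjections $E\to V$. On the resulting Grassmannian, the part of $\mathcal K$ of degree $|\nu|$ in $W^*$ is quasi-isomorphic to $\Lambda^{|\nu|}(\cR\otimes W^*)[\,|\nu|\,]$. By \eqref{ringel} and Lemma \ref{P} $i)$, its $\GL(W)$-cohomology with coefficients in $\bS_\nu W$ is $\bW_{\nu'}\cR[\,|\nu|\,]$.
\end{proof}

\begin{lemma}\label{closure}
\begin{enumerate}
\item[$i)$] Suppose that for every $t$ there are an admissible $M$ and a dominant $\mu$ with $\mu_1\leq-t$ and $C\mid r_\mu M$. Then $C$ is admissible.
\item[$ii)$] If $C$ is admissible and $D$ is geometric, then $C^\#$ and $D\circ C$ are admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
When the objects $M$ are geometric, $i)$ follows from Lemma \ref{sea} applied to their determinant twists. Conversely, let $C$ be admissible. For $t\gg0$ and then $N\gg 0$, the object $M=\bP(C\otimes\dt^t)(\kk^N)$ is geometric and polynomial. On polynomial objects $r_0$ takes the part of $\GL_b$-degree zero. Hence
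\[C=r_{(-t,\dots,-t)}(M\otimes\dt^{-t}),\qquad C^\#=r_{(-t,\dots,-t)}(M^\#\otimes\dt^{-t}).\]
The second formula shows that $C^\#$ is admissible. The first, together with $r_\mu r_\kappa=r_{(\mu,\kappa)}$, reduces $i)$ to the geometric case. Finally, Lemma \ref{P} $iii)$ gives $\bP(D\circ C)=\bP(D\circ\bP(C)(\kk^N))$ for $N\gg0$, and likewise after any determinant twist.
\end{proof}

Let $X=G/P$, with base point $o=V_a$. An $L$-module $N$ is the fiber at $o$ of a homogeneous bundle $\cM_N$. For a complex of $L$-modules put $J(N)=R\Gamma(X,\cM_{N^*})^*$. By Serre duality $J(C\boxtimes D)=(D\otimes\dt^{-a})\circ(C\otimes\dt^b)[ab]$, so
\begin{equation}\label{J}
J(C\boxtimes D)\text{ is admissible if $C$ is admissible and $D$ is geometric.}
\end{equation}
We use Serre vanishing in the following form. After a sufficiently ample twist, a homogeneous bundle on a Grassmannian has no higher cohomology, and its global sections agree with its sections on the big cell in any prescribed finite number of extreme $\GL_b$-degrees.

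For a $\mathfrak{gl}_n$-module $\Gamma$, define a natural endomorphism of $(\kk^n)^*\otimes\Gamma$ by
\[\theta(e_i^*\otimes m)=\sum_l e_l^*\otimes E_{li}m .\]
This is the Casimir operator familiar from \cite{CR}. Computing over $\Z$ shows that, for $\Gamma=\Delta(\lambda)$, it acts on the Weyl factor $\Delta(\lambda-\epsilon_i)$ by $\lambda_i+n-i$.

\begin{lemma}\label{gate}
If $C\in\cD_a$ is admissible and $c\in\F_p$, then
$T_cC:=\fib(\theta-c\colon V_a^*\otimes C\to V_a^*\otimes C)$ is admissible.
\end{lemma}

\begin{proof}
Take $b=1$ and $t\gg0$ with $t\equiv-c \pmod p$, and put $J=J(C\boxtimes\dt^{-t})$. By Serre vanishing, the two lowest $\GL_1$-degrees of $J$ are $J_{-t}=C$ and $J_{1-t}=\bigoplus_i E_{a+1,i}C\cong V_a^*\otimes C$. Thus $r_{1-t}J$ is the fiber of the coaction $J_{1-t}\to\fu^*\otimes J_{-t}$. This map is $\theta+t$, because $E_{l,a+1}E_{a+1,i}m=(E_{li}+t\delta_{il})m$. Now apply \eqref{J} and Lemma \ref{closure}.
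\end{proof}

Let $\rho=(n-1,\dots,1,0)$, and let $\St_n=\nabla((p-1)\rho)$ be the Steinberg module. The only eigenvalue of $\theta$ on $(\kk^n)^*\otimes\St_n\otimes\dt^u$ is $u$. The next result is modelled on the induction theorem of \cite{ABG}, \cite{AR} and on the localization theorem of \cite{BMR}. The modular versions of these theorems assume $p>n$, whereas our ranks are much larger than $p$, so a direct proof is given.

\begin{proposition}\label{induction}
Let $S=(\St_a\otimes\dt^u)\boxtimes(\St_b\otimes\dt^v)$ with $u\not\equiv v+a\pmod p$. Let $N=S\otimes N_0^{(1)}$ for a bounded complex $N_0$ of $L$-modules, and assume that the terms of $\cM_N$ have no higher cohomology. Then, in the derived category of $L$-modules,
\[N^*\otimes R\Gamma(U,\kk)^{(1)}\ \big|\ R\Gamma\big(U,J(N^*)\big).\]
\end{proposition}

\begin{proof}
The $L_1$-module $S$ is simple and projective. Let $\pr$ be the projection to its block, and write $\cM=\cM_N$. In the first two steps $N$ is a single module.

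\smallskip\noindent\textbf{Step 1.} \emph{The map $\sigma\colon\cQ^*\otimes\cM\to V^*\otimes\cM\to V_a^*\otimes\cM$ induces zero from $H_i(\fu,\cQ^*\otimes\cM)$ to $V_a^*\otimes\pr H_i(\fu,\cM)$.} Here Lie algebra homology is taken on sections over an affine open set.

Let $\theta$, $\theta_a$, $\theta_b$ be the operators for $G$, $\GL_a$, $\GL_b$. Let $s=\sum e_i^*\otimes m_i$ be a section of $\cQ^*\otimes\cM$ near $o$. For $i\leq a$ the $e_i^*$-coefficient of the section $E_{li}s$ vanishes at $o$, so $(E_{li}m_i)(o)=m_l(o)$. For $i>a$ the element $E_{li}$ lies in the Lie algebra of $P$ and acts through the fiber. Hence $(\theta s)(o)=(a+\theta_b)s(o)$. By equivariance, $\theta$ preserves $\cQ^*\otimes\cM$, and $\theta-(a+v)$ is nilpotent on it.

For any $\fg$-module $\Gamma$, the map $H_0(\fu,V^*\otimes\Gamma)\to V_a^*\otimes H_0(\fu,\Gamma)$ intertwines $\theta$ and $\theta_a$, since $E_{li}\in\fu$ for $l\leq a<i$. A free resolution of $\Gamma$ gives the same statement for all $H_i$. As $\theta_a-u$ is nilpotent on $V_a^*\otimes\pr H_i(\fu,\Gamma)$ and $u\neq a+v$ in $\kk$, the claim follows.

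\smallskip\noindent\textbf{Step 2.} \emph{For $\Gamma=H^0(X,\cM)$, evaluation at $o$ is a quasi-isomorphism $\pr(\Lambda^\bullet\fu\otimes\Gamma)\to N$.}

Consider $\mathcal C=\pr(\Lambda^\bullet\fu\otimes\mathrm{Fr}_*\cM)$, a complex of vector bundles on $X^{(1)}$ of length at most $\dim X$. For $x\in V_a$ let $\sigma_x\colon\cQ^*\to\cO$ be contraction with $x$. These maps are $\fu$-equivariant, and their images generate the ideal of $o$. By Step 1 and right exactness, $H_0(\mathcal C)$ is the skyscraper sheaf $N$.

The $p$-th power map $V_b^{*(1)}\otimes\St_b\to S^pV_b^*\otimes\St_b$ lifts to $(V_b^*)^{\otimes p}\otimes\St_b$. Indeed, its source is a Weyl module, and the kernel of the multiplication map has a good filtration. It follows that $\mathrm{Fr}^*\sigma_x\colon\mathrm{Fr}^*\cQ^*\otimes\cM\to\cM$ factors $\fu$-equivariantly through $\sigma_x\colon\cQ^*\otimes\cM\to\cM$. A local section $f$ of $\cQ^*$ gives a $\fg$-invariant section of $\mathrm{Fr}^*\cQ^*$, so multiplication by $\sigma_x(f)^p$ on $\cM$ factors in the same way. By Step 1, the ideal of $o$ in $X^{(1)}$ annihilates the homology of $\mathcal C$. The acyclicity lemma \cite{PS} now shows that $\mathcal C$ resolves $N$. Its terms have no higher cohomology, so we may take global sections.

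\smallskip\noindent\textbf{Step 3.} Let $D=\Dist(U)$, and let $\mathcal A=\Lambda^\bullet\fu\otimes D$ be the Koszul dg algebra on $\fu\subset D$. It is the graded dual of the de Rham complex of $U$, so $L_1$ acts trivially on its homology by Cartan's formula. Step 2 is natural in $N$, so it applies to complexes. It says that the map of dg $\mathcal A$-modules $\mathcal A\otimes_D\Gamma\to N$ becomes a quasi-isomorphism after applying $\pr$. Filter the bar constructions by length; these filtrations are finite in each $\GL_b$-degree. We obtain
\[\pr(\kk\otimes^{\mathbf L}_D\Gamma)=\pr\big(\kk\otimes^{\mathbf L}_{\mathcal A}(\mathcal A\otimes_D\Gamma)\big)\cong(\kk\otimes^{\mathbf L}_{\mathcal A}S)\otimes N_0^{(1)}.\]

The module $\St_{a+b}$ is free over $\Dist(U_1)$. Twisting it by a character of $P$ gives a $P$-module $\widetilde S$ with $\widetilde S/\fu\widetilde S=S$, so that $D^{(1)}\otimes^{\mathbf L}_D\widetilde S=S$. The Frobenius map $D\to D^{(1)}$ factors through $\mathcal A$, and the composite
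\[\kk\otimes^{\mathbf L}_D\widetilde S\longrightarrow\kk\otimes^{\mathbf L}_{\mathcal A}S\longrightarrow\kk\otimes^{\mathbf L}_{D^{(1)}}S\]
is an isomorphism. Therefore $N\otimes(\kk\otimes^{\mathbf L}_D\kk)^{(1)}$ is a summand of $\kk\otimes^{\mathbf L}_D\Gamma$. The proposition is the graded dual of this statement.
\end{proof}

\begin{definition}
Put $\Sigma C=\St_n\otimes C^{(1)}$, and let $\cS_n$ be the class of $C\in\cD_n$ for which $\Sigma C$ is admissible. For $H=\GL_{n_1}\times\dots\times\GL_{n_s}$, let $\cS(H)$ be the class of direct summands, homogeneous for each factor, of restrictions to $H$ of objects of $\cS_{n_1+\dots+n_s}$.
\end{definition}

The Andersen--Haboush identity and the projectivity of $\St$ over the Frobenius kernel \cite[II.3.19, II.10.2]{jantzen} give
\begin{equation}\label{AH}
\begin{gathered}
\Sigma H(\lambda)=H(p\lambda+(p-1)\rho),\qquad
\Sigma(C\circ D)=(\Sigma C\otimes\dt^{(p-1)b})\circ\Sigma D,\\
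\RHom(\Sigma C,\Sigma C')=\RHom(C,C'),\qquad
r_{p\mu+(p-1)\rho}\Sigma M=\Sigma(r_\mu M)\otimes\dt^{(p-1)b}.
\end{gathered}
\end{equation}
The last formula uses $R\Gamma(U_1,\St_{a+b})=(\St_a\otimes\dt^{(p-1)b})\boxtimes\St_b$. Hence $\cS_n$ contains all geometric objects. The classes $\cS(H)$ are closed under shifts, summands and $\#$. Write $\bQ(C)=\bP(C^\#)^\#$.

\begin{proposition}\label{calculus}
Let $C\in\cS(H\times\GL(W))$.
\begin{enumerate}
\item[$i)$] $C\otimes\nabla(\lambda)\in\cS(H\times\GL(W))$ for each dominant weight $\lambda$ of $\GL(W)$.
\item[$ii)$] $\RHom_{\GL(W)}(\Delta(\mu),C)\in\cS(H)$ for each dominant weight $\mu$ of $\GL(W)$.
\item[$iii)$] Apply $\bP$ or $\bQ$ in the variable $W$, and evaluate at a space $V'$. The result lies in $\cS(H\times\GL(V'))$. If $\GL(V')$ is already a factor of $H$, acting diagonally, then the result lies in $\cS(H)$.
\end{enumerate}
\end{proposition}

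\begin{proof}
Let $C\in\cS_a$, let $\nu$ be a partition, and take $b\geq|\nu|$. For $t\gg0$ and a suitable $c\in\{0,1\}$, Proposition \ref{induction} applies to
\[N^*=(\Sigma C\otimes\dt^c)\boxtimes\Sigma\big(\bW_\nu V_b^*\otimes\dt^{-t}\big),\]
and $J(N^*)$ is admissible by \eqref{J}. Apply $\RHom_{\GL_b}(\Sigma\,\dt^{-t},-)$ and let $t$ grow. By \eqref{AH} and Lemma \ref{closure},
\[C\otimes R\Gamma\big(\GL_b,\bW_\nu V_b^*\otimes R\Gamma(U,\kk)\big)\in\cS_a .\]
The Hochschild complex of $U$ is $\mathrm{Sym}(E^\bullet\otimes V_b)$, where $E^\bullet$ has normalization $V_a^*[-1]$. By Lemma \ref{P} $ii)$ and \eqref{ringel}, the second factor is $\bW_\nu(E^\bullet)=\bS_{\nu'}V_a^*[-|\nu|]$. After determinant twists, this shows that $\cS_a$ is closed under tensoring with every $\nabla(\lambda)$.

Consequently $\cS(H)$ is closed under tensoring with summands of restrictions of induced modules. If $W$ and $V'$ are standard representations of distinct factors, such summands include $\bS_\lambda W$ and $(\det W)^{-1}$, which proves $i)$. Up to determinants they also include $S^d(V'\otimes W^*)$, by Serre vanishing for $\kk\circ\dt^{-t}$.

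For $ii)$ it suffices to treat $M\in\cS_{a+b}$. Restriction to the open $U$-orbit embeds the induced module $\kk\circ\dt^{-t}$ into $\kk[U]\otimes\dt^{-t}$, with equality in as many of the lowest $\GL_b$-degrees as we like when $t\gg0$. Since $R\Gamma(U,M\otimes\kk[U])=M$,
\[\RHom_{\GL_b}(\Delta(\mu),M)=r_{\mu-(t,\dots,t)}\big(M\otimes(\kk\circ\dt^{-t})\big)\qquad(t\gg0).\]
This object lies in $\cS_a$ by \eqref{AH} and Lemma \ref{closure}.

Finally, if $C\in\cS_b$ then $\dt^t\circ C\in\cS_{a+b}$, and $\dt^t\boxtimes C$ is a summand of its restriction to $L$ for $t\gg0$. So a factor acting trivially can always be added. Part $iii)$ follows by tensoring with $S^d(V'\otimes W^*)$, applying $ii)$ with $\mu=0$, and using $\#$.
\end{proof}

\section{Arithmetic Complexes}\label{arithmetic}

Call a family $\cX$ of subsets of a finite set \emph{convex} if it contains every set lying between two of its members. Simplicial complexes, which include the empty face, are examples.

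\begin{definition}
Let $\cX$ be a convex family on an ordered set with weakly increasing labels $\ell(v)\in\{0,\dots,d\}$. For $\sigma=\{v_1<\dots<v_s\}$ put
\[\Lambda^\sigma=\Lambda^{\ell(v_1)}\otimes\Lambda^{\ell(v_2)-\ell(v_1)}\otimes\dots\otimes\Lambda^{d-\ell(v_s)}.\]
Let $\Lambda_\cX$ be the complex with $\bigoplus_{\sigma\in\cX,\,|\sigma|=s}\Lambda^\sigma$ in degree $s$. Its differential adds a vertex and comultiplies the corresponding exterior power, with the simplicial sign.
\end{definition}

If $\cX$ is the full simplex on the proper partial sums of a composition $\underline w$ of $d$, then $\Lambda_\cX$ is a shift of the resolution of the ribbon Schur functor with column lengths $\underline w$ \cite[Theorem 5.1]{RV}. The arithmetic complex $C^\kk_\bullet(\underline w)$ arises by replacing each $\Lambda^\sigma$ with $\kk$ and each comultiplication with a binomial coefficient.

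\begin{example}\label{example}
Let $p=2$. The differentials of $C^\kk_\bullet(1,1,5)\colon\kk\to\kk^2\to\kk$ have entries $\binom71=\binom72=1$ and $\binom61=\binom21=0$. So the augmented cochain complex of two points splits off. The points are the partial sums $1$ and $2$, and they are not joined because their sets of binary digits are incomparable.
\end{example}

The same mechanism works in general.

\begin{lemma}\label{ribbon}
For every $\cX$ and every $V$, the complex $\Lambda_\cX(V)$ lies in $\cS(\GL(V))$.
\end{lemma}

\begin{proof}
First suppose that $\cX$ is the complex of chains of a poset $\Pi$ on which $\ell$ is monotone. Choose distinct powers $q_x>d$ of $p$ for $x\in\Pi\sqcup\{*\}$, and let $m$ be their sum. Consider the ribbon $\lambda/\mu$ of size $d+m$ whose column lengths have the proper partial sums
\[s(x)=\ell(x)+\sum_{y\leq x}q_y\qquad(x\in\Pi).\]
For $\dim W'\gg0$ one has $\bS_{\lambda/\mu}=\RHom_{\GL(W')}(\Delta(\mu),\bS_\lambda(-\oplus W'))$, by the filtration of \cite[Theorem II.4.11]{ABW}. Take $\dim W=m$. By Proposition \ref{calculus} and duality,
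\[\RHom_{\GL(W)}\big(\bS_{\lambda/\mu}(V\oplus W),\Lambda^mW\big)^*\in\cS(\GL(V)).\]

Compute this object with the resolution of the ribbon. For $\sum m_i=m$, the complex $\RHom(\bigotimes\Lambda^{m_i}W,\Lambda^mW)$ is one-dimensional, spanned by multiplication. So there is one term $\bigotimes\Lambda^{d_i}V$ for each sequence of pairs $(d_i,m_i)$ with sum $(d,m)$ such that the proper partial sums of the $d_i+m_i$ are distinct values of $s$. The differential splits a pair, comultiplies, and multiplies by $\binom{m'+m''}{m'}$. The signs from commuting $\Lambda V$ past $\Lambda W$ are removed by rescaling each term by $(-1)^{\sum_{i<l}m_id_l}$.

By Kummer's theorem, the differential preserves the number of carries in the base $p$ addition $\sum m_i=m$. Thus the terms without carries span a direct summand. In such a term the $m_i$ are sums over disjoint sets of the $q_x$, and the binomial coefficients are $1$ by Lucas' theorem. Since $q_x>d$, a partial sum equals $s(x)$ exactly when the $d_i$ contribute $\ell(x)$ and the $m_i$ contribute $\sum_{y\leq x}q_y$. These terms therefore correspond to the chains of $\Pi$, and the summand is $\Lambda_\cX(V)$.

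Next let $\cX$ be a simplicial complex. Order $\Pi=\{(v,\sigma):v\in\sigma\in\cX\}$ by $(v,\sigma)\leq(v',\sigma')$ if $v\leq v'$ and $\sigma\supseteq\sigma'$, and label $(v,\sigma)$ by $\ell(v)$. Then $(v,\sigma)\mapsto v$ is a label-preserving simplicial map from the complex of chains of $\Pi$ to $\cX$. The preimage of a non-empty closed face $\tau$ is contractible, because the inequalities $(v,\sigma)\leq(v,\sigma\cap\tau)\geq(v,\tau)$ deform it onto a chain (cf.\ \cite[1.3]{quillen}). Filtering by the faces of $\cX$ shows that pullback is a quasi-isomorphism between the two complexes $\Lambda$.

Finally, a convex family is a difference $\cX_1\setminus\cX_2$ of families $\cX_2\subseteq\cX_1$ closed under subsets. Attach to $\cX_1$ the cone over $\cX_2$, with apex labelled $0$. The complex of the result is $\fib(\Lambda_{\cX_1}\to\Lambda_{\cX_2})\cong\Lambda_\cX$.
\end{proof}

\begin{corollary}\label{cube}
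Let $\cX$ be a convex family, with a non-zero space $V_v$ for each vertex $v$. The complex
\[\bigoplus_{\sigma\in\cX}\ \Big(\bigotimes_{v\in\sigma}V_v\otimes V_v^*\Big)[-|\sigma|],\]
whose differential is the signed sum of the coevaluations $\kk\to V_v\otimes V_v^*$, lies in $\cS(\prod_v\GL(V_v))$.
\end{corollary}

\begin{proof}
Let $n_v=\dim V_v$, and label $v$ by $1+\sum_{u<v}n_u$. Add new vertices labelled $\sum_{u\leq v}n_u$, and include all of them in every member of $\cX$. Then $\Lambda^\sigma$ has one factor for each $v$, equal to $\Lambda^1\otimes\Lambda^{n_v-1}$ if $v\in\sigma$ and to $\Lambda^{n_v}$ otherwise. Evaluate at $\bigoplus V_v$, pass to the summand in which the $v$-th factor involves only $V_v$, and divide by the determinants.
\end{proof}

\section{Main results}\label{results}

The proof of Theorem \ref{main} has two parts. Theorem \ref{steinberg} places an arbitrary Frobenius twist in the lowest cohomology of an object of $\cS_n$, and Lemma \ref{gate} then removes the Steinberg module. For the first part, Lemmas \ref{galleries} and \ref{kernels} describe any module by simplicial data, and Lemmas \ref{projector} and \ref{det} supply a cohomology class that realizes these data.

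Let $\cF$ and $\cT$ be families of subsets of $\{1,\dots,m\}$, of sizes $g$ and $g-1$ respectively. Define a polynomial functor by
\[\Phi_{\cF,\cT}(E)=\ker\Big(\bigoplus_{S\in\cF}E^{\otimes S}\longrightarrow\bigoplus_{T\in\cT}E\otimes E^{\otimes T}\Big).\]
If $T$ is $S$ without its $c$-th element, the corresponding component moves the $c$-th factor to the front and multiplies by $(-1)^{c-1}$. All other components vanish. The next proof rests on the fact that walking through adjacent facets permutes their vertices, as in Joswig's group of projectivities \cite{joswig}.

\begin{lemma}\label{galleries}
Let $g\geq3$, and let $z$ be a matrix over $\F_p[\mathfrak S_g]$. The kernel of $z$ on a direct sum of copies of $E^{\otimes g}$ is naturally isomorphic to $\Phi_{\cF,\cT}(E)$ for some $\cF$ and $\cT$.
\end{lemma}

\begin{proof}
Let $\mathfrak S_g$ act on $E^{\otimes g}$ by signed permutations. The kernel is the solution space of a system of equations $\sum\pm\pi f=0$, where $\pi\in\mathfrak S_g$ and the unknowns $f$ lie in $E^{\otimes g}$. After adding copies of unknowns and equations $f-f'=0$, each unknown occurs at most three times.

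Each ordering of a set $S\in\cF$ identifies $E^{\otimes S}$ with $E^{\otimes g}$, using the signed action. Suppose that two ordered members of $\cF$ differ in one position, and that their intersection is in $\cT$ and lies in no other member of $\cF$. Then the equation at that intersection says that their coordinates are opposite.

Choose pairwise disjoint ordered sets: one $S_f\in\cF$ for each unknown, and one $T\in\cT$ for each equation. For each term $\pm\pi f$ of the equation $T$, walk from $S_f$ as follows. A step replaces one entry of the current tuple, adds the new set to $\cF$, and adds the set of unchanged entries to $\cT$. Consecutive steps use different positions.
\begin{enumerate}
\item Replace all $g$ entries by new elements. Start at a different position for each occurrence of $f$.
\item If the sign requires it, make one more replacement by a new element.
\item Put the elements of $T$ into the $g-1$ positions prescribed by $\pi$.
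\end{enumerate}
This is possible since $g\geq3$. The set added to $\cT$ at a step lies only in the two sets joined by that step. Indeed, three consecutive sets of a walk share only $g-2$ elements, no element returns after leaving, and after the first step the added set contains an element private to the walk. The first steps from $S_f$ remove different elements. Also, $T$ lies only in the last sets of its own walks. So the coordinates along a walk are determined by $f$, its last set contributes $\pm\pi f$ to the equation at $T$, and the given system is recovered.
\end{proof}

\begin{lemma}\label{kernels}
For every homogeneous $\GL(V)$-module $M$ there are $t$, $\cF$ and $\cT$ with $M\otimes\dt^t\mid\Phi_{\cF,\cT}(V)$.
\end{lemma}

\begin{proof}
Let $R=\nabla((p^h-1)\rho)$ with $h\gg0$. By the tensor identity and Kempf vanishing, $R\otimes M$ and its dual have good filtrations. So $M$ embeds into the $G_1$-projective tilting module $R^*\otimes R\otimes M$. Repeating this with the cokernel, $M$ is the kernel of a map $T^0\to T^1$ of $G_1$-projective tilting modules.

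The indecomposable summands $T(\lambda)$ of $T^0$ and $T^1$ satisfy $\lambda_i-\lambda_{i+1}\geq p-1$ \cite[E.8]{jantzen}. After twisting by $\dt^t$ with $t\gg0$, these $\lambda$ are partitions of some $g\geq3$ into distinct parts. For a $p$-regular partition $\lambda$, the module $T(\lambda)$ is a summand of $V^{\otimes g}$ \cite[\S4]{erdmann}. Moreover $\kk[\mathfrak S_g]$ surjects onto $\mathrm{End}_{\GL(V)}(V^{\otimes g})$ \cite{dCP}. Hence $M\otimes\dt^t$ is the kernel of a matrix over $\F_q[\mathfrak S_g]$, for some finite field $\F_q$. Restriction of scalars to $\F_p$ replaces this kernel by the direct sum of its Galois conjugates, and Lemma \ref{galleries} applies.
\end{proof}

Let $I$ be the identity functor. For a functor $Y$, let $\partial Y(E)$ be the part of $Y(E\oplus\kk)$ of degree one in $\kk$. The exact functor $\partial$ is both left and right adjoint to $I\otimes-$. The unit $\eta\colon Y\to I\otimes\partial Y$ and the counit $\epsilon\colon I\otimes\partial Y\to Y$ are exchanged by $\#$. The action of the Lie algebra factors through $\eta$, so $\partial Y=0$ exactly when $Y$ is a Frobenius twist. For a complex $Y$ put $ZY=\fib(\eta)$, with its projection $ZY\to Y$.

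\begin{lemma}\label{projector}
Let $G=\GL(V)$ and $s\geq0$, and let $C$ be a bounded complex of $G$-modules with $H^i(G_1,C)=0$ for $i<0$. For $h\gg0$ the complex $Y=Z^h\bP(C)$ has the following properties.
\begin{enumerate}
\item[$i)$] $\RHom(B^{(1)},Y)=\RHom_G(B(V)^{(1)},C)$ for every functor $B$.
\item[$ii)$] $H^iY$ is zero for $i<0$, and is a Frobenius twist for $i\leq s$.
\item[$iii)$] The map $Y(V)\to C$ identifies $H^0Y(V)$ with the largest polynomial submodule of $H^0(G_1,C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part $i)$ follows by adjunction from $\partial B^{(1)}=0$. Suppose that the cohomology of a complex $Y'$ consists of twists below degree $i$. Then $ZY'$ has the same cohomology below degree $i$, and $H^iZY'$ is the kernel of $\eta$ on $H^iY'$. This kernel is a twist, because $\partial\eta$ is split injective. So for large $h$ all $H^iY$ with $i\leq s$ are twists.

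By the Hochschild--Serre spectral sequence, the complex in $i)$ has no negative cohomology, and its $H^0$ is $\Hom_G(B(V)^{(1)},H^0(G_1,C))$. If $Y$ had negative cohomology, taking $B^{(1)}$ to be the lowest one would contradict this. Taking $B$ to be a divided power of $V^*\otimes-$ gives $iii)$ by Yoneda's lemma.
\end{proof}

\begin{lemma}\label{det}
Let $n=pr$, $j=(p-1)r$, $V=\kk^n$ and $G=\GL(V)$. For $h\gg0$ put $A=Z^h\Lambda^n[j]$, and let $\alpha\colon A\to\Lambda^n[j]$ be the projection.
\begin{enumerate}
\item[$i)$] $H^i(G_1,\dt)=0$ for $i<j$.
\item[$ii)$] $H^iA$ is zero for $i<0$ and is a twist for $i\leq j$. Moreover $H^0A=B^{(1)}$ for a functor $B$ with $\Hom(I^{\otimes r},B)\neq0$.
\item[$iii)$] $\alpha$ induces an injection $B(V)^{(1)}\to H^j(G_1,\dt)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The weights of $H^i(G_1,\dt)$ are divisible by $p$. By the spectral sequence of \cite[I.9.13--I.9.16]{jantzen}, each of them is congruent modulo $p$ to $(1,\dots,1)$ plus a sum of at most $i$ roots. View these roots as the edges of a graph on $n$ vertices. Adding the coordinates in a connected component shows that its size is divisible by $p$. So there are at most $r$ components, and $i\geq n-r=j$.

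The rest follows from Lemma \ref{projector} with $C=\dt[j]$, since $\bP(\dt)=\Lambda^n$. Here we use that $\Ext^j((I^{(1)})^{\otimes r},\Lambda^n)$ contains $\Ext^{p-1}(I^{(1)},\Lambda^p)^{\otimes r}$ by the exponential property of $\Lambda$, and that this space is non-zero \cite[\S4]{FS}.
\end{proof}

\begin{theorem}\label{steinberg}
For every homogeneous $\GL(V')$-module $M$ there is $C\in\cS(\GL(V'))$ with no negative cohomology such that $M^{(1)}\mid H^0C$.
\end{theorem}

\begin{proof}
By Lemma \ref{kernels}, after a determinant twist we may assume that $M\mid\Phi(V')$, where $\Phi=\Phi_{\cF,\cT}$ has ground set $\{1,\dots,m\}$. Choose an even $r\geq\dim V'$, and use the notation of Lemma \ref{det}. We construct a complex $K$ in $\cS_n$, compute its $G_1$-cohomology, and extract $M$ from it.

\smallskip\noindent\textbf{Step 1.} \emph{The class $\cS_n$ contains
\[K=\fib\Big(\bigoplus_{S\in\cF}A(V)^{\otimes S}\longrightarrow\bigoplus_{T\in\cT}\dt[j]\otimes A(V)^{\otimes T}\Big),\]
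where the component removing the $c$-th element of $S$ is $(-1)^{c-1}\alpha$ on that factor.}

Let $\dim W=2n$, and let $Y$ be a functor of degree $n$. By adjunction and Lemma \ref{P},
\[\bP\big(W\otimes Y(W)\otimes W^*\big)=\partial(I\otimes Y)=Y\oplus(I\otimes\partial Y).\]
The trace on $W\otimes W^*$ induces $(\dim W,\epsilon)=(0,\epsilon)$. Dually, $\bQ$ sends the coevaluation $Y(W)\to Y(W)\otimes W\otimes W^*$ to the direct sum of the arrows
\begin{equation}\label{unit}
0\longrightarrow Y\qquad\text{and}\qquad \eta\colon Y\longrightarrow I\otimes\partial Y.
\end{equation}
This is natural in $Y$, and there is no cohomology in other degrees.

Take vertices $(i,c)$ with $1\leq i\leq m$ and $0\leq c\leq h$. Let $\dim V_{i,0}=1$, and $\dim V_{i,c}=2n$ for $c\geq1$. For a set $\sigma$ of vertices put $S(\sigma)=\{i:(i,0)\notin\sigma\}$. Let $\cX$ consist of those $\sigma$ that have $S(\sigma)\in\cF\cup\cT$ and contain no pair $\{(i,0),(i,c)\}$ with $c\geq1$. This family is convex.

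Start with the complex of Corollary \ref{cube}, and discard the groups $\GL(V_{i,0})$, which act trivially. For each $i$, tensor with $\Lambda^nV_{i,1}$. Then for $c=1,\dots,h$, apply $\bQ$ in the variable $V_{i,c}$, evaluate at $V_{i,c+1}$, and keep the summand given by the second arrow of \eqref{unit}. Here $V_{i,h+1}=V$ for all $i$. These operations are computed term by term, and the result lies in $\cS_n$ by Proposition \ref{calculus}.

In the result, the terms with $S(\sigma)=S$ form the tensor product of $Z^h\Lambda^n(V)$ for $i\in S$ and $\Lambda^nV=\dt$ for $i\notin S$. Adding the vertex $(i,0)$ applies the projection $Z^h\Lambda^n\to\Lambda^n$. If the vertices $(i,0)$ are ordered first, its sign is $(-1)^{\#\{l<i\,:\,l\notin S\}}$. Rescaling by $(-1)^{\sum_{l\in S}(l-1)}$ turns this into the required sign. A shift and a determinant twist now give $K$. No further signs arise, since $j$ is even.

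\smallskip\noindent\textbf{Step 2.} \emph{$H^i(G_1,K)=0$ for $i<0$, and $H^0(G_1,K)=\Phi(B(V))^{(1)}$.}

The tensor powers of $A(V)$ have no negative cohomology, and $G_1$ acts trivially on their cohomology in degrees at most $j$. By Lemma \ref{det} $i)$, neither of the two terms defining $K$ has negative $G_1$-cohomology. In degree zero the map between them is
\[\bigoplus_{S\in\cF}\big(B(V)^{(1)}\big)^{\otimes S}\longrightarrow\bigoplus_{T\in\cT}H^j(G_1,\dt)\otimes\big(B(V)^{(1)}\big)^{\otimes T}.\]
This is the map defining $\Phi$, followed by the injection of Lemma \ref{det} $iii)$.

\smallskip\noindent\textbf{Step 3.} By \eqref{unit}, the operation $Z$ is a summand of a shift of the following one: evaluate at a large space $W$ of dimension divisible by $p$, tensor with $(W\otimes W^*)/\kk=\nabla(1,0,\dots,0,-1)$, and apply $\bQ$. Hence $(Z^{h'}\bP K)(V)\in\cS_n$ for all $h'$. For $h'\gg0$, Lemma \ref{projector} shows that this complex has no negative cohomology and that its $H^0$ is $\Phi(B(V))^{(1)}$.

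Write $V=V'\oplus\kk^s$, where $s\geq r-1$, and restrict to $\GL(V')\times\GL_1^s$. Since $\Hom(I^{\otimes r},B)\neq0$, the part of $B(V)$ of $\GL_1^s$-weight $\chi=(1^{r-1},0,\dots,0)$ is a non-zero sum of copies of $V'$. So $\Phi(V')$ is a summand of the part of $\Phi(B(V))$ of weight $g\chi$. Take $C$ to be the part of our complex of weight $pg\chi$.
\end{proof}

It remains to remove the Steinberg module.

\begin{proof}[Proof of Theorem \ref{main}]
Let $n=d+1$, $V=\kk^n$, $G=\GL(V)$ and $q=p^e$. Note that $e\geq2$. By Theorem \ref{steinberg} applied to $F^{(e-2)}(V)$, there is an admissible complex $C$ with no negative cohomology and with $\St_n\otimes F^{(e)}(V)\mid H^0C$.

The module $\St_n$ is a quotient of $V^{\otimes s}$ for $s=(p-1)\binom n2$, so $(V^*)^{\otimes s}\otimes\St_n$ has non-zero invariants. The $s$ successive operators $\theta$ on this module commute and have eigenvalues in $\F_p$. So some simultaneous eigenspace $Q$, with eigenvalues $c_1,\dots,c_s$, has $Q^G\neq0$. By Lemma \ref{gate} the complex $C'=T_{c_s}\cdots T_{c_1}C$ is admissible. It has no negative cohomology, and $Q\otimes F^{(e)}(V)\mid H^0C'$ because the Lie algebra acts trivially on twists. By \eqref{goal}, it suffices to prove that
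\begin{equation}\label{last}
H^0\bP\big(Q\otimes F^{(e)}(V)\big)=Q^G\otimes F^{(e)}.
\end{equation}

The coordinates of the weights of $Q$ add up to $0$ and lie between $-s$ and $(p-1)d$. By hypothesis $s+(p-1)d=(p-1)d(d+3)/2<q$. By Steinberg's tensor product theorem, the composition factors of $Q\otimes F^{(e)}(V)$ are the $L(\kappa+q\mu)$, with $L(\kappa)$ a factor of $Q$ and $L(\mu)$ a factor of $F(V)$. Since $\mu_n=0$, such a factor is polynomial only if $\kappa=0$. Hence all weights of the largest polynomial submodule are divisible by $q$, and $G_e$ acts trivially on it. As $Q^{G_e}$ has only the weight zero, this submodule is $Q^G\otimes F^{(e)}(V)$.

The functors $Y$ with $Y=H^0\bP(Y(V))$ are closed under direct sums and kernels. By Lemma \ref{P} $ii)$ they include the tensor products $S^\nu$ of at most $d+1$ symmetric powers. Now $S^{a(e)}$ is the kernel of the comultiplication $S^{qa}\to\bigoplus_{0<i<q}S^{qa-i}\otimes S^i$, so they include $S^{\nu(e)}$ for all partitions $\nu$ of $d$. Finally, $F$ is the kernel of a map between sums of the injective functors $S^\nu$, so they include $F^{(e)}$. This proves \eqref{last}.
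\end{proof}

\section{Applications and Future Work}\label{applications}

This section proves Theorem \ref{second} and records the questions that the method leaves open.

\begin{proof}[Proof of Theorem \ref{second}]
Part $i)$ is Theorem \ref{main} for the simple functor of highest weight $\mu$.

For $ii)$, put $L=\bigotimes_{i=0}^4I^{(2i+1)}$, and let $E_i\supset L$ be obtained by enlarging the factor $I^{(2i+1)}$ to $S^{p(2i)}$. The quotient $S^p/I^{(1)}$ is simple of highest weight $(p-1,1)$. By Steinberg's tensor product theorem, $L$ and the five functors $L_i=E_i/L$ are simple and pairwise non-isomorphic. Multiplication embeds $E_i$ into a symmetric power, which has simple socle, so $E_i$ is a non-split extension. Given a space $W$ with subspaces $W_0,\dots,W_4$, push $\bigoplus W_i\otimes E_i$ out to an extension
\[0\longrightarrow W\otimes L\longrightarrow F\longrightarrow\bigoplus_iW_i\otimes L_i\longrightarrow0.\]
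An endomorphism of $F$ is a family of endomorphisms of $W$ and of the $W_i$ compatible with the extension class, that is, an endomorphism of $W$ preserving each $W_i$. Every finite dimensional algebra is the algebra of such endomorphisms for some five subspaces \cite{brenner}. The Frobenius twist is fully faithful, so Theorem \ref{main} gives $ii)$.

For $iii)$, consider the central element
\[\frac12\Big(\sum_{i,l}E_{il}E_{li}-N\sum_iE_{ii}\Big)=\sum_{i<l}E_{li}E_{il}+\sum_i\left(\binom{E_{ii}}2-(i-1)E_{ii}\right)\]
of the integral distribution algebra of $\GL_N$. It acts by a scalar on the local sections of $\cO(\lambda)$ over $\mathbb Q$, hence over $\Z$ and over $\kk$. It therefore acts by a scalar on every cohomology group. On a tensor power of $V=\kk^N$ it acts as the sum of all transpositions. So on $V\otimes S^{p-1}V$ it is a scalar plus the composite $V\otimes S^{p-1}V\to S^pV\to V\otimes S^{p-1}V$, which is non-zero and has square zero.
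\end{proof}

The construction gives no control over the complementary summand, so we do not know whether a twist of each functor defined over $\F_p$ is equal to some $\mathcal P^j_\lambda$. The bound on $e$ is probably not optimal: only two twists are used before the proof of \eqref{last}. It would be interesting to know whether a single twist always suffices. For simple functors the obstruction in Theorem \ref{second} $iii)$ vanishes, and it remains open whether they all occur with no twist.

\end{document}
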